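\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathrm D}
\newcommand{\N}{\mathcal N}
\newcommand{\No}{\mathring{\mathcal N}}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\SG}{\nu_{\mathrm{SG}}}

\title{Sine-Gordon on the plane up to $8\pi$: the FBSDE and the mass gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the massive sine-Gordon field on $\R^2$ for all $\beta^2<8\pi$ and every real coupling constant. It is a random shift of the Gaussian free field, and the shift solves a forward-backward stochastic differential equation (FBSDE). For couplings of any size with the sign of a positive activity, and for small couplings of the other sign, the infinite volume limit is unique, satisfies the Osterwalder--Schrader axioms and has a mass gap.
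\end{abstract}

\tableofcontents

\section{Introduction}

This paper constructs the sine-Gordon Euclidean quantum field theory (EQFT)
\[
\text{``}\SG(d\varphi)\propto\exp\Big(-\lambda\int_{\R^2}\cos(\beta\varphi)\Big)\mu(d\varphi)\text{''}
\]
in infinite volume throughout the subcritical range $0<\beta^2<8\pi$. Here $\mu$ is the Gaussian free field with covariance $(m^2-\Delta)^{-1}$ and $m>0$. By scaling we take $m=1$, and we put $L=1-\Delta$. For $\lambda<0$ the model describes a Yukawa gas with positive activity.

We use the regularisation of Gubinelli and Meyer \cite{GM}. Let
\[
\dot G_t=t^{-2}e^{-L/t},\qquad G_t=\int_0^t\dot G_r\,dr=L^{-1}e^{-L/t},\qquad W_t=\int_0^t\dot G_r^{1/2}dB_r,
\]
with $B$ a cylindrical Brownian motion on $L^2(\R^2)$, so that $W_\infty\sim\mu$. Put $\lambda_t=\lambda e^{\beta^2G_t(0)/2}$. For $T<\infty$ and a measurable $\rho:\R^2\to[0,1]$ of compact support, set
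\[
V_T(\varphi)=\lambda_T\int\rho\cos(\beta\varphi),\qquad \nu^{\rho,T}\propto e^{-V_T}\operatorname{Law}(W_T).
\]
The effective potential and force at scale $t$ are
\[
V_t(\varphi)=-\log\E\,e^{-V_T(\varphi+W_T-W_t)},\qquad F_t^{\rho,T}=\D V_t.
\]
We write $\rho\to1$ for convergence in $L^1_{\rm loc}$. Measures converge weakly on $H^{-\varepsilon,-n}$, the Sobolev space $H^{-\varepsilon}$ with weight $\langle x\rangle^{-n}$, for any $\varepsilon>0$ and $n>2$.

The main theorem of \cite{GM} removes both cut-offs for $\beta^2<6\pi$, with uniqueness in infinite volume for small $|\lambda|$. We prove the following.

\begin{theorem}\label{thm:main}
Let $0<\beta^2<8\pi$ and $\lambda\in\R$.
\begin{enumerate}[a)]
\item There is $t_*$ such that, for $t\ge t_*$, the forces $F^{\rho,T}_t$ converge to a limit $F_t$ as $(\rho,T)\to(1,\infty)$. This limit is globally Lipschitz and equals $-\beta\lambda_t\sin(\beta\varphi)$ to leading order, in the sense of Proposition~\ref{prop:force}.
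\item The family $(\nu^{\rho,T})$ is tight. Every accumulation point as $(\rho,T)\to(1,\infty)$ is $\operatorname{Law}(W_\infty+Z_\infty)$, where, on a suitable filtered probability space,
\begin{equation}\label{eq:limit}
Z_t=-\int_0^t\dot G_r\,\E_r[F_u(W_u+Z_u)]\,dr,\qquad u\ge t\vee t_*.
\end{equation}
For every $0<s<2-\beta^2/4\pi$, the norms $\|Z_\infty\|_{C^s(B(x,1))}$ have Gaussian tails, uniformly in $x$.
\item The limit $\nu^\rho=\lim_{T\to\infty}\nu^{\rho,T}$ exists. There is $\lambda_0=\lambda_0(\beta)>0$ such that $\SG=\lim_{\rho\to1}\nu^\rho$ exists for all $\lambda\in(-\infty,\lambda_0]$. If $|\lambda|\le\lambda_0$, the two limits may be taken jointly.
\end{enumerate}
\end{theorem}

Correlations decay exponentially on the whole half-line of couplings in c). Call $\mathcal O$ a \emph{local observable} if it is a Lipschitz function of finitely many $\varphi(f_i)$ with $f_i\in C_c^\infty$.

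\begin{theorem}\label{thm:gap}
Let $0<\beta^2<8\pi$ and $\lambda\in(-\infty,\lambda_0]$. There is $m_*>0$ such that for all local observables
\[
\big|\Cov_{\SG}\big(\mathcal O_1(\varphi),\mathcal O_2(\varphi(\cdot+x))\big)\big|\le C_{\mathcal O_1,\mathcal O_2}\,e^{-m_*|x|}.
\]
\end{theorem}

\begin{theorem}\label{thm:OS}
Let $0<\beta^2<8\pi$. For every $\lambda\ne0$, each accumulation point in Theorem~\ref{thm:main}\,b) has Gaussian tails and is not Gaussian. Accumulation points of $\nu^\rho$ along reflection symmetric $\rho$ are reflection positive. For $\lambda\le\lambda_0$, the measure $\SG$ satisfies all the Osterwalder--Schrader axioms, the vacuum is unique, and the Hamiltonian has no spectrum in $(0,m_*)$.
\end{theorem}

For Theorem~\ref{thm:main} we estimate the exact force uniformly in the field, without any expansion. Its Hessian is a multiplication operator up to a second order error. This yields an approximate gauge invariance, \eqref{eq:gauge}, from which the sharp Gaussian damping of each charge can be read off. For Theorem~\ref{thm:gap} we show that the same estimates imply the FKG inequality. We then prove that, in two dimensions, FKG and Gaussian domination force exponential decay.

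\begin{remark}
For $\lambda>\lambda_0$ we prove neither uniqueness nor Euclidean invariance. Theorem~\ref{thm:gap} is not expected to hold for all positive $\lambda$: at $\beta^2=4\pi$ this is the massive Schwinger model at $\theta=\pi$, where a phase transition is predicted \cite{Co}. The drift has Gaussian tails, whereas below $6\pi$ it is shown in \cite{GM} to be bounded. Our $m_*$ is not explicit.
\end{remark}

\subsection{Related work}

Ultraviolet stability for $\beta^2<8\pi$ goes back to \cite{NRS}. Dimock and Hurd \cite{DH} treated this range at small coupling; gaps in their argument are discussed by Pelai\v c \cite{Pe}, who constructs the measure on the torus for every coupling. Bonnefont, Rajam\"aki and Vargas \cite{BRV} do so on bounded domains. Meyer \cite{Me} extends the FBSDE method to $\beta^2<\frac67\,8\pi$ in finite volume, and lists the construction on $\R^2$ for all $\lambda$ and all $\beta^2<8\pi$ as open.

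The work closest to Section~\ref{sec:flow} is that of Radu \cite{Ra}. To extend the log-Sobolev inequality of \cite{BB} to $8\pi$, he proves a field independent Hessian bound for the lattice model. He also separates the part of the potential that is invariant under constant shifts, and bounds its Hessian by differences. The first bound in \eqref{eq:hess} is a continuum counterpart of his estimate. Our treatment of the charged part is different, and we also prove convergence of the flow.

Monotonicity in the volume and Gaussian domination for $\lambda\le0$ are due to Fr\"ohlich and Park \cite{FP}. Exponential decay was known at weak coupling \cite{FS,GM}, and for the massless model at $\beta^2=4\pi$ \cite{BW}; see \cite{Bh} for the marginal theory at $8\pi$. To our knowledge Theorem~\ref{thm:gap} is new at large $|\lambda|$ for every $\beta$. On a lattice, subcritical sharpness for real spins is proved in \cite{PV}. Our argument is different and works in the continuum. It borrows the covariance identity of stochastic localisation \cite{El,BBD}, Newman's inequality \cite{Ne}, and the idea of a finite size criterion for monotone systems \cite{MO}.

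\subsection{Notation and assumptions}

We assume $\lambda\neq0$ and put $\delta=1-\beta^2/8\pi$, $\alpha=1-\delta/2$, $\eps_t=|\lambda_t|/t$ and $\bar t=t\vee1$. From $\dot G_r(x)=(4\pi r)^{-1}e^{-1/r-r|x|^2/4}$ we get $|\lambda_t|\asymp|\lambda|t^{1-\delta}$ for $t\ge1$, and
\begin{equation}\label{eq:lam}
1\le\lambda_s/\lambda_t\le(s/t)^{1-\delta},\qquad \eps_s\le(t/s)^\delta\eps_t\qquad(s\ge t).
\end{equation}
Local norms at scale $t$ are
\[
[h]_t(x)=t^{-\alpha/2}\sup_{y,y'\in B(x,t^{-1/2})}\frac{|h(y)-h(y')|}{|y-y'|^\alpha},\qquad
|h|_t(x)=\sup_{B(x,t^{-1/2})}|h|+[h]_t(x),
\]
and $\|h\|_t=\int|h|_t$. With $\kappa_t^\gamma(x)=te^{-\gamma\sqrt t|x|}$ we define
\[
\N_t^\gamma(h,k)=\int|h|_t\,(\kappa^\gamma_t*|k|_t),\qquad \No_t^\gamma(h,k)=\int[h]_t\,(\kappa^\gamma_t*[k]_t).
\]
We omit $\gamma$ when it is $1$. Clearly $|hk|_t\le|h|_t|k|_t$. For $s\ge t$ we have $|h|_s\le|h|_t$ and $[h]_s\le(t/s)^{\alpha/2}[h]_t$. By a covering argument, $|h|_t$ and $[h]_t$ are bounded by a constant times their averages over $B(x,2t^{-1/2})$. Hence
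\begin{equation}\label{eq:norms}
\|hk\|_t\lesssim\N_t(h,k),\qquad \No^{1/4}_s\lesssim(t/s)^\alpha\No_t\quad(s\ge16t).
\end{equation}

Write $W_{t,s}=W_s-W_t$. We use the elementary bounds
\begin{equation}\label{eq:heat}
|\nabla^j\dot G_r|_{\bar r}\lesssim\bar r^{-2+j/2}\kappa^\gamma_{\bar r}\quad(\gamma<1),\qquad \|[W_{t,s}]_{\bar s}(x)\|_{L^p}\lesssim\sqrt p .
\end{equation}
The second also holds for $|W_{t,s}|_{\bar s}$ if $s\le16\bar t$.

Constants never depend on the cut-offs or on the field unless this is indicated. Up to Lemma~\ref{lem:lin}, and in Lemma~\ref{lem:rough}, they are also independent of $\lambda$ and locally uniform in $\beta$, with $\alpha$ held fixed.

\section{The FBSDE with cut-offs}

Fix $\rho$ and $T$. Then $V_t$ is an even function of $\varphi|_{\operatorname{supp}\rho}$ with bounded derivatives of all orders. It is invariant under $\varphi\mapsto\varphi+2\pi/\beta$. We write
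\[
F_t(h;\varphi)=\D V_t(\varphi)h,\qquad A_t(h,k;\varphi)=\D^2V_t(\varphi)(h,k),
\]
for $\varphi\in C^\alpha_{\rm loc}$, and $(\dot G_rF)(x)=F(\dot G_r(x-\cdot))$. The flow is frozen at $T$: for $s>T$ we set $V_s=V_T$, $W_s=W_T$ and $\lambda_s=\lambda_T$, and integrals along the flow stop at $T$. This preserves \eqref{eq:lam}.

The process started from $\varphi$ at scale $t$ is the solution of
\begin{equation}\label{eq:sde}
X_s=\varphi+W_{t,s}-\int_t^s\dot G_rF_r(X_r)\,dr.
\end{equation}
We recall some standard consequences of the formulas of It\^o and Girsanov; see \cite[Section 2]{GM} and \cite{BBD}. The law of $X$ is that of $\varphi+W_{t,\cdot}$, tilted by $e^{-V_T}$ evaluated at the endpoint. The process $F_r(X_r)$ is a martingale, so
\begin{equation}\label{eq:fbsde}
X_s=\varphi+W_{t,s}-\int_t^s\dot G_r\E_r[F_s(X_s)]\,dr,\qquad F_t(\varphi)=\E F_s(X_s).
\end{equation}
Let $\eta_s$ be the derivative of $X_s$ with respect to $\varphi$ in the direction $k$. With all terms evaluated along $X$,
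\begin{equation}\label{eq:ric}
\begin{aligned}
A_t(h,k)=\E A_s(h,\eta_s)&=\E A_s(h,k)-\Cov(F_s(h),F_s(k))\\
&=\E A_s(h,k)-\int_t^s\E A_r(h,\dot G_rA_rk)\,dr.
\end{aligned}
\end{equation}
For $s\le T$ and $\theta_z=(G_s-G_t)(z-\cdot)$, the Cameron--Martin formula gives
\begin{equation}\label{eq:CM}
A_t(h,\theta_z)=\Cov\big(F_s(h;X_s),X_s(z)\big).
\end{equation}
If $t=0$ and $\varphi=0$, then $X_T\sim\nu^{\rho,T}$. Moreover, the tilt does not affect the bridge:
\begin{equation}\label{eq:bridge}
(X_s-G_sG_T^{-1}X_T)_{s\le T}\ \text{ is Gaussian, independent of $X_T$, and its law does not depend on $V_T$.}
\end{equation}

\section{Analysis of the flow equation}\label{sec:flow}

\subsection{The Fourier representation}

Let $F$ and $A$ be the first two derivatives of any smooth potential that is invariant under $\varphi\mapsto\varphi+2\pi/\beta$. The part of charge $q\in\mathbb Z$ is
\[
F^q(h;\varphi)=\frac\beta{2\pi}\int_0^{2\pi/\beta}e^{-iq\beta c}F(h;\varphi+c)\,dc,
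\]
and similarly for $A$. For a symmetric bilinear form $\B$ put
\[
\mathring\B(h,k)=\B(h,k)-\B(hk,1).
\]
This vanishes when $\B$ is a multiplication operator.

Since $A^q(h,1)=iq\beta F^q(h)$, the $\tau$-derivative of $F^q(he^{iq\beta(1-\tau)\psi};\varphi+\tau\psi)$ involves only $\mathring A^q$. Integrating it gives
\begin{equation}\label{eq:gauge}
F^q(h;\varphi+\psi)=F^q(he^{iq\beta\psi};\varphi)+\int_0^1\mathring A^q\big(he^{iq\beta(1-\tau)\psi},\psi;\varphi+\tau\psi\big)\,d\tau.
\end{equation}
By Parseval and Cauchy--Schwarz,
\begin{equation}\label{eq:tail}
\sum_{|q|>N}|F^q(h;\varphi)|\lesssim N^{-1/2}\sup_c|A(h,1;\varphi+c)|.
\end{equation}
Finally, $\int\theta_z^2\,dz$ is the constant $\|\theta_0\|_{L^2}^2$, so
\begin{equation}\label{eq:rec}
A(h,1)=\|\theta_0\|_{L^2}^{-2}\int\big[A(h\theta_z,\theta_z)-\mathring A(h\theta_z,\theta_z)\big]\,dz.
\end{equation}
For $1\le t$ and $s=16t\le T$ we have $\|\theta_0\|^{-2}_{L^2}\int\|h\theta_z\|_t\,dz\lesssim\|h\|_t$.

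\begin{lemma}\label{lem:sym}
Let $\B$ be a symmetric form given by a finite measure of compact support, and let $\gamma\in(0,1]$. If $|\B|\le\N^\gamma_s$, then $|\mathring\B|\lesssim\gamma^{-3}\No_s^{\gamma/2}$.
\end{lemma}

\begin{proof}
By scaling let $s=1$. Take a smooth $\chi$ supported in $B(0,1)$ with integral $1$, and put $\chi_z=\chi(\cdot-z)$. Then $2\mathring\B=\int\B_z\,dz$, where
\[
\B_z(h,k)=\B(\chi_zh,k)+\B(h,\chi_zk)-\B(\chi_zhk,1)-\B(hk,\chi_z).
\]
By symmetry $\B_z$ vanishes if $h$ or $k$ is constant. We may therefore replace $h$ and $k$ by $h-h(z)$ and $k-k(z)$.

Let $I_h(z,y)$ be the integral of $[h]_1$ over the $5$-neighbourhood of the segment $[z,y]$. Then $|h-h(z)|_1\lesssim I_h(z,y)$ at $y$ and on $B(z,2)$. Thus
\[
|\B_z(h,k)|\lesssim\int e^{-\gamma|z-y|}I_h(z,y)I_k(z,y)\,dy.
\]
Fix $v=y-z$. Two points $x,x'$ can both lie in the neighbourhood only if $|v|\ge|x-x'|-10$, and then only for a set of $z$ of measure $O(\langle v\rangle)$. Integrating over $z$ and $v$ proves the claim.
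\end{proof}

\subsection{One step of the flow}

\begin{lemma}\label{lem:step}
Suppose that $s\ge1$ and $|A_s|\le K|\lambda_s|\N_s$ for all fields. Let either $t=s/16$ and $\gamma=1/2$, or $0\le t\le s=1$ and $\gamma\in(0,1)$. If $K\eps_s$ is small, depending on $\gamma$, then the following hold.
\begin{enumerate}[a)]
\item The symmetric form $\B_t(\varphi)=A_t(\varphi)-\E A_s(X_s)$ satisfies $|\B_t|\lesssim K^2\eps_s|\lambda_s|\N_s^\gamma$.
\item For every $\varphi$ there is a deterministic $\Phi$, equal to $0$ if $\varphi=0$, such that for $c\in[0,2\pi/\beta]$ the process started from $\varphi+c$ satisfies
\[
\sup_x\big\||X_s-\Phi-c-W_{t,s}|_s(x)\big\|_{L^2}\lesssim K\eps_s.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If a functional obeys $|F(h)|\le\int|h|_sf$, then $|\dot G_rF|_s\le g_r*f$, where $g_r$ bounds $\dot G_r$ and its first two rescaled derivatives on balls of radius $2s^{-1/2}$. For some $\gamma'\in(\gamma,1)$ we have $\int_t^sg_r\,dr\lesssim s^{-1}\kappa_s^{\gamma'}$. Put
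\[
\mathcal K=K|\lambda_s|\,\kappa_s*\int_t^sg_r\,dr\lesssim K\eps_s\kappa_s^{\gamma'}.
\]
Summing the Neumann series, for bounded $u\ge0$,
\begin{equation}\label{eq:neu}
u\le\mathcal K*(u+v)\quad\Longrightarrow\quad u\lesssim K\eps_s\,\kappa^\gamma_s*v.
\end{equation}

Differentiating \eqref{eq:fbsde} gives $\eta_s-k=-\int_t^s\dot G_r\E_r[A_s\eta_s]\,dr$. So \eqref{eq:neu} applies to $u=\||\eta_s-k|_s\|_{L^\infty(\PP)}$ and $v=|k|_s$. Since $\B_t(h,k)=\E A_s(h,\eta_s-k)$, this proves a).

For b), solve $\Phi=\varphi-\int_t^s\dot G_rF_s(\Phi)\,dr$ by contraction. As $F_s(0)=0$, we get $\Phi=0$ when $\varphi=0$. Then
\[
X_s-\Phi-c-W_{t,s}=-\int_t^s\dot G_r\E_r[F_s(X_s)-F_s(\Phi)]\,dr.
\]
Now \eqref{eq:neu} applies with $v=\||c+W_{t,s}|_s\|_{L^2}\lesssim1$.
\end{proof}

\subsection{Estimates on the force}

\begin{proposition}\label{prop:force}
There is $\eps_*=\eps_*(\beta)>0$ with the following property. If $t_*\ge1$ and $\eps_{t_*}\le\eps_*$, then for all $t\ge t_*$ and all $\varphi$,
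\begin{gather}
|A_t|\lesssim|\lambda_t|\N_t,\qquad|\mathring A_t|\lesssim\eps_t|\lambda_t|\No_t,\label{eq:hess}\\
|F_t(h;\varphi)|\lesssim|\lambda_t|\big(\|h\|_t+\eps_t\No_t(h,\varphi)\big),\label{eq:growth}\\
\Big|F_t(h;\varphi)+\beta\lambda_t\int\rho h\sin(\beta\varphi)\Big|\lesssim\eps_t^{1/5}|\lambda_t|\int|h|_t\,(1+\kappa_t*[\varphi]_t)^2.\label{eq:first}
\end{gather}
\end{proposition}

We fix $t_*$ independently of the cut-offs, with $t_*=1$ when $|\lambda|$ is small.

\begin{proof}
We show $|A_t|\le K|\lambda_t|\N_t$ by downward induction. The constant $K\ge1$ is chosen below, and until then the implicit constants do not depend on it. For $t\ge T$ we have $A_t(h,k)=-\beta^2\lambda_T\int\rho hk\cos(\beta\varphi)$. So the bound holds for large $K$, and $\mathring A_t=0$. Assume the bound at all scales $\ge16t$. Steps 1 and 2 then apply at $t$ and at every larger scale.

\emph{Step 1: the non-local part.} Iterating the definition of $\B$ gives a finite sum
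\begin{equation}\label{eq:sum}
\mathring A_t=\sum_{j\ge0}\E\,\mathring\B_{16^jt}(X_{16^jt}).
\end{equation}
Put $s=16^{j+1}t$. By Lemmas~\ref{lem:sym} and \ref{lem:step}, \eqref{eq:lam} and \eqref{eq:norms}, the $j$-th term is
\[
\lesssim K^2\eps_s|\lambda_s|\No_s^{1/4}\lesssim K^2\eps_s|\lambda_t|\No_t.
\]
Since $\delta>0$, the $\eps_s$ decay geometrically. Hence
\begin{equation}\label{eq:ring}
|\mathring A_t|\lesssim K^2\eps_t|\lambda_t|\No_t.
\end{equation}

\emph{Step 2: the charges.} Let $s=16t$ and $q\ne0$. By \eqref{eq:fbsde} and Lemma~\ref{lem:step}\,b), uniformly in $c\in[0,2\pi/\beta]$,
\[
F_t(h;\varphi+c)=\E F_s(h;\Phi+c+W_{t,s})+O(K^2\eps_s|\lambda_s|\|h\|_s).
\]
Take the $q$-th Fourier coefficient and apply \eqref{eq:gauge} with $\psi=W_{t,s}$. The field $\Phi$ is deterministic, and $\E e^{iq\beta W_{t,s}(x)}=(\lambda_t/\lambda_s)^{q^2}$. Using \eqref{eq:ring} at scale $s$, we obtain
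\begin{equation}\label{eq:charge}
F^q_t(h;\varphi)=(\lambda_t/\lambda_s)^{q^2}F^q_s(h;\Phi)+O(|q|K^2\eps_s|\lambda_s|\|h\|_s).
\end{equation}
Divide by $\lambda_t$ and iterate up to $T$, where only the charges $\pm1$ are present. The errors are summable, and
\begin{equation}\label{eq:Fq}
\sup_\varphi|F_t^q(h;\varphi)|\lesssim\big(1_{|q|=1}+|q|K^2\eps_t\big)|\lambda_t|\|h\|_t.
\end{equation}

\emph{Step 3: closing the induction.} For $N\ge1$ put $E=1+N^2K^2\eps_t+KN^{-1/2}$. We claim that
\begin{equation}\label{eq:A1}
|A_t(h,1)|\lesssim E|\lambda_t|\|h\|_t.
\end{equation}
If $s=16t>T$, this follows from Lemma~\ref{lem:step}\,a) and the explicit form of $A_T$.

Otherwise, \eqref{eq:Fq} and \eqref{eq:tail} at scale $s$ give $|F_s-F_s^0|(h)\lesssim E|\lambda_t|\|h\|_t$ for all fields. The derivative of $F^0_s$ is $\mathring A^0_s$. So \eqref{eq:ring} and Lemma~\ref{lem:step}\,b) give
\[
\|F_s(h;X_s)-F^0_s(h;\Phi)\|_{L^2}\lesssim E|\lambda_t|\|h\|_t,\qquad \Var X_s(z)\lesssim1.
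\]
By \eqref{eq:CM}, $|A_t(h,\theta_z)|\lesssim E|\lambda_t|\|h\|_t$. Now \eqref{eq:rec} and \eqref{eq:ring} prove \eqref{eq:A1}.

Since $A_t(h,k)=A_t(hk,1)+\mathring A_t(h,k)$, we conclude that $|A_t|\le C_1E|\lambda_t|\N_t$, with $C_1$ independent of $K$ and $N$. Choose $K\ge3C_1$, then $N\ge K^2$, and then $\eps_*\le(NK)^{-2}$ small enough for Lemma~\ref{lem:step}. Then $E\le3$ and the induction closes. This proves \eqref{eq:hess}.

\emph{Step 4: consequences.} Since $F_t$ is odd, $F^0_t(h;0)=0$. So \eqref{eq:gauge} with $q=0$ gives $|F^0_t(h;\varphi)|\lesssim\eps_t|\lambda_t|\No_t(h,\varphi)$. Also $F_t-F_t^0$ is bounded by \eqref{eq:A1}. This proves \eqref{eq:growth}.

At $\varphi=0$ we have $\Phi=0$, so iterating \eqref{eq:charge} gives
\[
F_t^{\pm1}(h;0)=\pm\tfrac i2\beta\lambda_t\int\rho h+O(\eps_t|\lambda_t|\|h\|_t).
\]
Use \eqref{eq:gauge} to move from $0$ to $\varphi$. Bound the charges $2\le|q|\le N$ by \eqref{eq:Fq} and the rest by \eqref{eq:tail}, now with $N\asymp\eps_t^{-2/5}$. This proves \eqref{eq:first}.
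\end{proof}

\begin{lemma}\label{lem:lin}
Let $\gamma\in(0,1)$ and $|\nabla\log w|\le\gamma$. Suppose that $t\ge t_*$, or that $t\ge0$ and $|\lambda|$ is small depending on $\gamma$. If $|k|_{\bar t}\le w$, then for all $r\ge t$,
\[
|\eta_r|_{\bar r}\lesssim w,\qquad|A_t(\dot G_r(x-\cdot),k)|\lesssim|\lambda|\,\bar r^{-1-\delta}w(x).
\]
\end{lemma}

\begin{proof}
Fix $\gamma'\in(\gamma,1)$. We have $|A_u|\lesssim|\lambda_{\bar u}|\N^{\gamma'}_{\bar u}$ for $u\ge t$, by \eqref{eq:hess} and, for $u<1$, by Lemma~\ref{lem:step}\,a). Let $y_u=\sup|\eta_u|_{\bar u}/w$. The equation $\dot\eta_u=-\dot G_uA_u\eta_u$ and \eqref{eq:heat} give
\[
y_r\le1+C\int_t^r|\lambda_{\bar u}|\bar u^{-2}y_u\,du.
\]
Gronwall's lemma proves the first bound. The second follows from $A_t(h,k)=\E A_r(h,\eta_r)$.
\end{proof}

\subsection{Dependence on the cut-offs}

We first compare two ultraviolet cut-offs in a volume of polynomial size.

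\begin{lemma}\label{lem:stab}
There is $\zeta>0$ such that the following holds for each $t\ge t_*$ and all large $S$. If $\operatorname{supp}\rho\subset B(0,S)$, if $T,T'\ge16^3S$, and if $\sup[\varphi]_t\le\log^2S$, then
\[
|F^{\rho,T}_t(h;\varphi)-F_t^{\rho,T'}(h;\varphi)|\lesssim_t S^{-\zeta}\|h\|_t.
\]
\end{lemma}

\begin{proof}
Primes refer to $T'$, and $\hat F=F-F'$, $\hat A=A-A'$. Put $R=\log^2S$ and $\Lambda=B(0,S)$. The potentials see only the field in $\Lambda$. So we may compose any field with the nearest point projection onto $\Lambda$, and suprema of field norms need only be taken over $\Lambda$.

Call $\varphi$ \emph{moderate at scale $r$} if $\sup_\Lambda[\varphi]_r\le R$. This property is stable under adding constants and under increasing $r$. Let $d_r$ be the least constant such that $|\hat F_r(h;\varphi)|\le rd_r\|h\|_r$ for all such $\varphi$. For $\vartheta\in(0,1/2]$, to be fixed later, put $t_0=S^\vartheta$ and
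\[
\mathsf d=S^{-\delta/11}+\sup_{t_0\le r\le16^3S}d_r/\eps_r.
\]
This is finite by \eqref{eq:growth}. By \eqref{eq:first},
\begin{equation}\label{eq:top}
d_r/\eps_r\lesssim R^2S^{-\delta/5}\qquad(S\le r\le16^3S).
\end{equation}

\emph{Step 1: the paths.} Let $t_*\le t\le16S$, and start $X$ and $X'$ from a field $\varphi$ that is moderate at scale $t$. By standard Gaussian bounds, outside an event of probability $O(S^{-n})$ for every $n$, we have $\sup_\Lambda[W_{t,r}]_r\le R^{3/4}$ for all $r\le16^3S$.

On the good event, \eqref{eq:sde}, \eqref{eq:growth} and Gronwall's lemma bound $|X_r-\varphi-W_{t,r}|_r$ by $C\eps_tR$. Also $[\varphi]_r\le16^{-\alpha/2}R$ for $r\ge16t$. After decreasing $\eps_*$, it follows that $X_r$, $X'_r$ and $\varphi+W_{t,r}$ are moderate at scale $r$ for $16t\le r\le16^3S$. So are convex combinations of these fields and $\varphi$. On the bad event we use Proposition~\ref{prop:force}. Its contribution is then $O(S^{-3})$ in each estimate below, with an extra factor $|q|$ in Step 3.

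Put $s_j=16^jt$ and $\Delta_j=\sup_x\||X_{s_j}-X'_{s_j}|_{s_j}(x)\|_{L^2}$. By \eqref{eq:fbsde} and \eqref{eq:hess},
\begin{equation}\label{eq:Dj}
\Delta_j\le\Delta_{j-1}+C(d_{s_j}+S^{-3}+\eps_{s_j}\Delta_j).
\end{equation}
In Steps 2 and 3 let $t\ge t_0$. For $j\ge1$ and $s=s_j\le16^3S$ we then get
\begin{equation}\label{eq:paths}
\Delta_j\lesssim\eps_t\mathsf d,\qquad\|F_s(h;X_s)-F'_s(h;X'_s)\|_{L^2}\lesssim\mathsf d|\lambda_s|\|h\|_s.
\end{equation}

\emph{Step 2: the Hessians.} By \eqref{eq:ric}, $-\E\B_{s_{j-1}}(X_{s_{j-1}})$ is the covariance of the martingale increment of $F_r(X_r)$ over $[s_{j-1},s_j]$. Let $\hat\B$ be the difference of these forms for the two flows, and let $s=s_j$. Then \eqref{eq:paths} and \eqref{eq:growth} give the first of the bounds
\[
|\hat\B(h,k)|\lesssim R\,\mathsf d\,\lambda_s^2\|h\|_s\|k\|_s,\qquad|\hat\B|\lesssim\eps_s|\lambda_s|\N_s^{1/2},
\]
and Lemma~\ref{lem:step}\,a) gives the second.

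Decompose $h$ and $k$ with a partition of unity at length $s^{-1/2}$, and use the better bound for each pair of pieces. Since $\mathsf d\ge S^{-1}$, we have $\min(\mathsf d,e^{-v/2})\lesssim\mathsf d\,e^{-v/R}$ for $v\ge0$. Therefore $|\hat\B|\lesssim R\,\mathsf d\,\eps_s|\lambda_s|\N_s^{1/R}$.

Apply Lemma~\ref{lem:sym} and sum as in \eqref{eq:sum}. For the terms with $s_j>16^3S$ use the a priori bound, which contributes a factor $S^{-\delta}\le\mathsf d\,t_0^{-\delta}$. For moderate fields and $t_0\le t\le16S$ this yields
\begin{equation}\label{eq:dring}
|(\mathring A_t-\mathring A'_t)(h,k)|\le R^C\mathsf d\,t_0^{-\delta}|\lambda_t|\|h\|_t\sup_\Lambda[k]_t.
\end{equation}
Next, \eqref{eq:CM} and \eqref{eq:paths} give $|\hat A_t(h,\theta_z)|\lesssim R\,\mathsf d|\lambda_t|\|h\|_t$. With \eqref{eq:rec} and \eqref{eq:dring},
\begin{equation}\label{eq:dA}
|\hat A_t(h,k)|\le R^C\mathsf d|\lambda_t|\|h\|_t\sup_\Lambda|k|_t.
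\end{equation}

\emph{Step 3: the charges.} Let $t\le S$ and $s=16t$. By \eqref{eq:paths}, and then by \eqref{eq:dA} at scale $s$, we may replace $\hat F_t(h;\varphi)$ first by $\E\hat F_s(h;X_s)$ and then by $\E\hat F_s(h;\varphi+W_{t,s})$. The error is at most $R^C\mathsf d\,t_0^{-\delta}|\lambda_t|\|h\|_t$. Take Fourier coefficients and use \eqref{eq:gauge} with \eqref{eq:dring}. For $q\neq0$ we get
\[
\hat F^q_t(h;\varphi)=(\lambda_t/\lambda_s)^{q^2}\hat F^q_s(h;\varphi)+O\big(|q|R^C\mathsf d\,t_0^{-\delta}|\lambda_t|\|h\|_t\big).
\]
Iterate this $O(\log S)$ times, until \eqref{eq:top} applies. Bound $\hat F^0_t$ by \eqref{eq:gauge}, \eqref{eq:dring} and $\hat F_t^0(h;0)=0$. Bound the charges $|q|>N$ by \eqref{eq:tail} and \eqref{eq:dA}. The result is
\[
d_t/\eps_t\le R^C\big(NS^{-\delta/5}+N^2t_0^{-\delta}\mathsf d+N^{-1/2}\mathsf d\big).
\]
Let $N$ be a large power of $R$. For large $S$ we conclude that $\mathsf d\le3S^{-\delta/11}$.

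\emph{Step 4: the remaining scales.} For $t_*\le t\le t_0$, \eqref{eq:fbsde} and \eqref{eq:Dj} with $j=1$ give $d_t\le C(d_{16t}+S^{-3})$. Hence $d_t\lesssim t_0^{C'}S^{-\delta/11}$, with $C'$ independent of $\vartheta$. Choose $\vartheta$ small.
\end{proof}

\begin{proposition}\label{prop:conv}
Let $t\ge t_*$. If $T\to\infty$ and $\rho\to\rho_\infty$ in $L^1_{\rm loc}$, then $F_t^{\rho,T}(h;\varphi)$ converges to a limit that depends on the cut-offs only through $\rho_\infty$. For each $C$, the convergence is uniform over $|h|_t\le Ce^{-|x|/2}$ and $|\varphi|_t\le C\langle x\rangle$.
\end{proposition}

\begin{proof}
By the exponential decay in \eqref{eq:hess}, it suffices to consider $\sup[\varphi]_t\le C$. Write $f(\rho,T)=F^{\rho,T}_t(h;\varphi)$. Along the linear interpolation from $\rho$ to $\rho'$, the derivative of $V_t(\varphi)$ is $\lambda_T\E\int(\rho'-\rho)\cos(\beta X_T)$. Differentiating in the direction $h$ and using Lemma~\ref{lem:lin},
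\begin{equation}\label{eq:crude}
|f(\rho,T)-f(\rho',T)|\lesssim T\int|\rho-\rho'|e^{-|x|/2}.
\end{equation}

Let $\rho_n=\rho1_{B(0,2^n)}$ and $T_n=16^32^n$. For $T\ge T_{n+1}$, Lemma~\ref{lem:stab} lets us replace $T$ by $T_{n+1}$ in $f(\rho_{n+1},T)-f(\rho_n,T)$, and then \eqref{eq:crude} applies. So this difference is $O(2^{-n\zeta})$. For the last $n$ with $T_n\le T$, \eqref{eq:crude} gives $|f(\rho,T)-f(\rho_n,T)|\lesssim Te^{-cT}$. Summing,
\[
|f(\rho,T)-f(\rho_n,T_n)|\lesssim2^{-n\zeta}\qquad(T\ge T_n),
\]
uniformly in $\rho$. By \eqref{eq:crude}, $f(\rho_n,T_n)$ is continuous in $\rho$ for fixed $n$. The claim follows.
\end{proof}

This proves Theorem~\ref{thm:main}\,a).

\section{Analysis of the FBSDE}

In this section $X=W+Z$ starts from $0$ at scale $0$.

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
For every $\lambda\in\R$, $p\ge2$ and $j\ge0$, uniformly in $x$ and in the cut-offs,
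\[
\|[X_t]_t(x)\|_{L^p}\lesssim\sqrt p\quad(t\ge1),\qquad\|\nabla^j\dot Z_r(x)\|_{L^p}\lesssim\sqrt p\,\bar r^{-1-\delta+j/2}.
\]
\end{lemma}

\begin{proof}
Let $u_t=\sup_x\|[X_t]_t(x)\|_{L^p}$, which is finite. For $t\ge t_*\vee2$, insert \eqref{eq:growth} into the equation $Z_t=-\int_0^t\dot G_r\E_rF_t(X_t)\,dr$. We have $[Z_t]_t\lesssim t^{-1/2}\sup|\nabla Z_t|$ locally. We also have $\int[\nabla\dot G_r]_t\lesssim t^{-1/2}\bar r^{-1}$ for $r\le t$. Therefore
\[
u_t\lesssim\sqrt p+|\lambda_t|+\eps_t^2\log t\cdot u_t.
\]
Fix $t=t_1$ so large that the last term can be absorbed. Then $u_{t_1}\lesssim\sqrt p$. For $t\ge t_1$, \eqref{eq:sde} and \eqref{eq:growth} give
\[
u_t\lesssim\sqrt p+\int_{t_1}^t\eps_r(1+u_r)\,\frac{dr}r,
\]
so $u_t\lesssim\sqrt p$ by Gronwall's lemma. Finally, $\dot Z_r=-\dot G_r\E_rF_{r\vee t_1}(X_{r\vee t_1})$. Now \eqref{eq:growth} and \eqref{eq:heat} give the bound on $\dot Z$, and with it the bound on $u_t$ for $t\le t_1$.
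\end{proof}

\subsection{Recovering the EQFT}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,b)]
By Lemma~\ref{lem:apriori} and the Sobolev embedding, $\int_t^\infty\|\dot Z_r\|_{C^s(B(x,1))}\,dr$ has $L^p$ norm at most $C\sqrt p\,\bar t^{-c}$ for every $s<2\delta$. This gives the Gaussian tails. It also gives tightness of $\nu^{\rho,T}$ and of the processes $(W,Z)$ on $[0,\infty]$, with marginals at finite scales tight in $C^\infty_{\rm loc}$.

Take a limit in law, with the filtration generated by $(W,Z)$. Then $W$ is still a Brownian martingale with covariance $G_t$. For $t'\le t\le u$ and $u\ge t_*$, the variable
\[
Z_t-Z_{t'}+(G_t-G_{t'})F_u(X_u)
\]
has conditional mean zero at scale $t'$. This property passes to the limit by Proposition~\ref{prop:conv} and Lemma~\ref{lem:apriori}, and so does the martingale property of $F_u(X_u)$. The difference of the two sides of \eqref{eq:limit} is therefore a continuous martingale of finite variation, and it vanishes.
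\end{proof}

\subsection{Uniqueness}\label{sec:unique}

For $\lambda\le0$ we use two inequalities of Fr\"ohlich and Park \cite{FP}. Consider a centred Gaussian field $\varphi$ with covariance $\Gamma$.
\begin{itemize}
\item If its law is tilted by $\exp\int z\cos(\beta\varphi)$ with $z\ge0$, then $\Cov(\cos\varphi(f),\cos\varphi(g))\ge0$.
\item If its law is tilted by any positive mixture of the functions $\cos\varphi(g)$, then \emph{Gaussian domination} holds:
\begin{equation}\label{eq:GD}
\E e^{\varphi(f)}\le e^{\frac12\langle f,\Gamma f\rangle}.
\end{equation}
\end{itemize}
The second follows from the Gaussian identity $\E[e^{\varphi(f)}\cos\varphi(g)]=e^{\frac12\langle f,\Gamma f\rangle}\cos\langle f,\Gamma g\rangle\,\E\cos\varphi(g)$. For $\lambda\le0$, expanding the exponential shows that $e^{-V_T}$ is such a mixture.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,c)]
By \eqref{eq:bridge}, in any limit $X_t$ is $e^{-L/t}X_\infty$ plus a fixed independent Gaussian field. The range of $e^{-L/t}$ is dense, so the law of one $X_t$ determines that of $X_\infty$.

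\emph{Finite volume.} Let $T_n\to\infty$ and $\rho_n\to\rho$ in $L^1$, with supports in a fixed ball, and let $t=t_*$. The law of $X_t$ has density proportional to $e^{-V_t(\varphi)+V_t(0)}$ with respect to $\operatorname{Law}(W_t)$. We have
\[
V_t(\varphi)-V_t(0)=\int_0^1F_t(\chi\varphi;\tau\varphi)\,d\tau
\]
for a cut-off function $\chi$ equal to $1$ on the ball. By Proposition~\ref{prop:conv}, this converges uniformly on sets bounded in $C^\alpha$. The laws are tight, so the normalising constants converge as well. Thus
\begin{equation}\label{eq:finvol}
\nu^{\rho_n,T_n}\to\nu^\rho,
\end{equation}
where the limit depends only on $\rho$. By a diagonal argument, $\nu^{\rho_n}\to\nu^\rho$ as well.

\emph{Small coupling.} Let $|\lambda|\le\lambda_0$, where $\lambda_0$ is so small that $t_*=1$ and Lemmas~\ref{lem:step} and \ref{lem:lin} apply with $\gamma=1/2$. For two pairs of cut-offs, put $u=\||X_1-X_1'|_1\|_{L^2}$. By \eqref{eq:fbsde}, $u\le\mathcal K*u+v$, where
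\[
v=\int_0^1\big\||\dot G_r(F_1-F_1')(X_1)|_1\big\|_{L^2}\,dr.
\]
By Proposition~\ref{prop:conv} and Lemma~\ref{lem:apriori}, $v$ is bounded and tends to zero pointwise as both pairs tend to $(1,\infty)$. By \eqref{eq:neu}, so does $u$. Hence $X_1$ converges.

\emph{Negative coupling.} By the first inequality above, $\nu^{\rho,T}(e^{i\varphi(f)})$ is non-decreasing in $\rho$. The same then holds for $\nu^\rho$. For any ball $B$,
\[
\nu^{\rho1_B}(e^{i\varphi(f)})\le\nu^\rho(e^{i\varphi(f)})\le\sup_{B'}\nu^{1_{B'}}(e^{i\varphi(f)}).
\]
Let $\rho\to1$ and then $B\uparrow\R^2$. The characteristic functionals converge, and tightness concludes the proof.
\end{proof}

The family $(\nu^\rho)$ is covariant under Euclidean motions, so $\SG$ is Euclidean invariant.

\section{Decay of correlations}

Throughout this section $\lambda\le\lambda_0$. Put $P=e^{-L/2T}$ and
\[
\tilde\nu(d\phi)\propto e^{-V_T(P\phi)}\mu(d\phi),
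\]
so that $P\phi\sim\nu^{\rho,T}$. For $u\ge0$ let $\Gamma_u=(L+u)^{-1}$, let $\zeta_u$ be a centred Gaussian field with covariance $\Gamma_u$, and set
\[
U_u(\psi)=-\log\E e^{-V_T(P(\psi+\zeta_u))},\qquad\Sigma_u(\psi)=\Gamma_u-\Gamma_u\,\D^2U_u(\psi)\,\Gamma_u.
\]
Thus $\Sigma_u(\psi)$ is the covariance of $\psi+\zeta_u$ under the tilted law. In particular $\Sigma_0(0)$ is the covariance of $\tilde\nu$.

\subsection{Weak coupling}

\begin{lemma}\label{lem:rough}
Let $\gamma\in(0,1)$, and let $|\lambda|$ be small depending on $\gamma$. Put $c_x=P\Gamma_0(x-\cdot)$. For all fields,
\[
|A_0(c_x,k)|\lesssim|\lambda|\sup_ye^{-\gamma|x-y|}|k|_1(y),\qquad|A_0(c_x,c_y)|\lesssim|\lambda|e^{-\gamma|x-y|}.
\]
\end{lemma}

\begin{proof}
We have $c_x=\int_0^{2T}g_{r,x}\,dr$ with $g_{r,x}=\dot G_r(x-\cdot)$. The first bound follows from Lemma~\ref{lem:lin} with $w=e^{\gamma|x-\cdot|}$.

For the second let $v\le r$. By \eqref{eq:ric},
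\[
A_0(g_{r,x},g_{v,y})=\E A_v(g_{r,x},g_{v,y})-\int_0^v\E A_\tau(g_{r,x},\dot G_\tau A_\tau g_{v,y})\,d\tau.
\]
By Lemma~\ref{lem:lin} and \eqref{eq:heat}, the first term is $O(|\lambda|\bar r^{-1-\delta}\bar v^{-1}e^{-\gamma|x-y|})$. The same lemma and the symmetry of $A_\tau$ give
\[
|\dot G_\tau A_\tau g_{v,y}|_{\bar\tau}\lesssim|\lambda|\bar v^{-1-\delta}\bar\tau^{-1}e^{-\gamma|\cdot-y|}.
\]
So the integral obeys the same bound as the first term. This bound is integrable over $v\le r$.
\end{proof}

For $|\lambda|\le\lambda_0$ we deduce that
\begin{equation}\label{eq:weak}
|\Sigma_0(\psi)(x,y)|\le\Gamma_0(x-y)+Ce^{-|x-y|/2}\quad\text{for all }\psi.
\end{equation}
By \eqref{eq:weak} for small $|\lambda|$, and by \eqref{eq:GD} for $\lambda\le0$,
\begin{equation}\label{eq:subg}
\tilde\nu(e^{\phi(f)})\le e^{C\|f\|_{L^2}^2}.
\end{equation}
In particular $\phi(f)-\phi(Pf)\to0$. So $\tilde\nu\to\nu^\rho$ as $T\to\infty$, with convergence of moments.

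\subsection{The FKG inequality}

The regularised measures need not be ferromagnetic. The next lemma shows that the defect disappears as $T\to\infty$. Put $\mathsf e(x)=e^{-|x|/2}$.

\begin{lemma}\label{lem:pos}
For every large $M$, every $\rho$, all $T\ge T_0(\rho,M)$ and all $\psi$,
\begin{gather}
-T^{-1}\mathsf e(x)\mathsf e(y)\le\Sigma_M(x,y)\le\Gamma_M(x-y)+Ce^{-|x-y|},\label{eq:pos}\\
|\D^2U_M(\Gamma_M(x-\cdot),k)|\lesssim_M\sup_ye^{-|x-y|}|Pk|_1(y).\label{eq:Uk}
\end{gather}
\end{lemma}

\begin{proof}
Let $1\le u\le\sqrt T$. We have $P^2\Gamma_u=e^{u/T}e^{-(L+u)/T}\Gamma_u$. After rescaling lengths by $\sqrt{1+u}$, the function $U_u$ is therefore the function $U_0$ of a model with unit mass. That model has cut-off $T/(1+u)$, frequency $\beta e^{u/2T}$, and a coupling constant of order $|\lambda|u^{-\delta}$.

Hence Lemma~\ref{lem:rough} applies for $u\ge u_0(\gamma)$ and large $T$. With $z=\sqrt{1+u}\,|x-y|$, it gives
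\begin{equation}\label{eq:Su}
|\Sigma_u(x,y)-\Gamma_u(x-y)|\lesssim u^{-\delta}e^{-\gamma z}.
\end{equation}
With $\gamma=1/2$ we obtain \eqref{eq:Uk}, the upper bound in \eqref{eq:pos}, and $\int|\Sigma_u(x,y)|\,dy\le2/u$ for $u\ge M$.

Let $n(u)$ be the supremum of the negative part of $\Sigma_u(\psi)(x,y)$ over $\psi$, $x$ and $y$. We have $\Gamma_u(x-y)\gtrsim e^{-z/\gamma}$. So \eqref{eq:Su} permits a negative value only where $e^{-z/\gamma}\lesssim u^{-\delta}e^{-\gamma z}$. It follows that $n(u)\lesssim u^{-\delta/(1-\gamma^2)}$. Taking $\gamma$ close to $1$ gives $n(\sqrt T)\lesssim T^{-8}$.

Now apply \eqref{eq:ric} to the flow $U_u$, whose covariance has rate $\Gamma_u^2=-\partial_u\Gamma_u$. Along its process, $\D^2U_u$ has drift $\D^2U_u\,\Gamma_u^2\,\D^2U_u$. By the product rule, $\Sigma_u$ has drift $-\Sigma_u^2$. Thus
\[
\Sigma_v=\E\Sigma_{\sqrt T}+\int_v^{\sqrt T}\E\,\Sigma_u^2\,du,\qquad\text{so}\qquad n(v)\le n(\sqrt T)+\int_v^{\sqrt T}\frac{4n(u)}u\,du.
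\]
Gronwall's lemma gives $n(M)\lesssim T^{-6}$.

Finally, $|\lambda_T|\lesssim T$ and the covariance formula in \eqref{eq:ric} give the crude bound $|\Sigma_M-\Gamma_M|(x,y)\le C_\rho T^3\mathsf e(x)^2\mathsf e(y)^2$. The geometric mean of the two bounds on the negative part proves \eqref{eq:pos}.
\end{proof}

We now observe the field through noise. Let $Y=\sqrt M\phi+\xi$, with $\phi\sim\tilde\nu$ and $\xi$ an independent white noise. The law of $Y$ is the Gaussian measure with precision $1-M\Gamma_M\ge(1+M)^{-1}$, tilted by the bounded function $e^{-U_M(\sqrt M\Gamma_MY)}$. Put
\[
\Psi(Y)=\frac M2\langle Y,\Gamma_MY\rangle-U_M(\sqrt M\Gamma_MY)+\frac M{2T}\langle\mathsf e,Y\rangle^2.
\]
Let $E\subset L^2$ be the finite dimensional space of functions that are supported in a large box and constant on the cells of a fine dyadic grid. On $E$ define
\[
\PP(dY)\propto\exp\big(-\tfrac12\|Y\|^2_{L^2}+\Psi(Y)\big)\,dY.
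\]

By \emph{the limit} we mean $E\uparrow L^2$, then $T\to\infty$, then $\rho\to1$. In the first of these limits the Gaussian covariances converge strongly, and the tilt is a bounded continuous function of the smooth field $P\Gamma_MY$ on $\operatorname{supp}\rho$. In the second, the rank one term disappears by \eqref{eq:subg}. So in the limit the variables $Y(f)$, $f\in L^2$, converge jointly with their moments to those of $\sqrt M\phi+\xi$, where $\phi\sim\SG$.

The Hessian of $\Psi$ is $M(\Sigma_M+T^{-1}\mathsf e\otimes\mathsf e)$, which has a non-negative kernel. Hence $\PP$, its conditional measures and their linear tilts satisfy the FKG inequality \cite{KR}. We use the following two consequences.
\begin{itemize}
\item Multiplying such a measure by an increasing density increases it stochastically.
\item If $|\D v_i|\le k_i$ pointwise, then $Y(k_i)\pm v_i$ is increasing. This gives Newman's inequality \cite{Ne},
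\begin{equation}\label{eq:newman}
|\Cov(v_1,v_2)|\le\Cov(Y(k_1),Y(k_2)).
\end{equation}
\end{itemize}
Take the limit, and then let $M\to\infty$, so that $Y/\sqrt M\to\phi$. Then \eqref{eq:newman} holds for local observables under $\SG$. In particular,
\[
\Cov_{\SG}(\phi(f),\phi(g))=\iint f(x)g(x+y)\,\mathsf S(dy)\,dx
\]
for a positive measure $\mathsf S$, which is finite by \eqref{eq:subg}. Theorem~\ref{thm:gap} thus reduces to
\begin{equation}\label{eq:goal}
\int e^{m_*|y|}\,\mathsf S(dy)<\infty.
\end{equation}
For $|\lambda|\le\lambda_0$ this follows from \eqref{eq:weak}. From now on $\lambda<0$ is arbitrary and $M$ is fixed.

\subsection{Conditional measures}

Let $b(Y)\in E$ be the $L^2$-gradient of $\Psi|_E$. It is odd and increasing. By \eqref{eq:pos}, the kernel of $\D b$ is bounded by a deterministic symmetric kernel $\sigma$ with
\begin{equation}\label{eq:sigma}
\sup_x\|e^{|x-\cdot|/4}\sigma(x,\cdot)\|_{L^2}\lesssim1.
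\end{equation}

Define $\bar b$ like $b$, but with $U_M$ replaced by its average over constant shifts. By \eqref{eq:Uk} with $k=1$, we have $|b-\bar b|\lesssim1$. Since Lemma~\ref{lem:pos} holds for all $\psi$, also $0\le\D\bar b\le\sigma$. The Hessian of the averaged potential annihilates constants. So the row sums of $\D\bar b$ are at most $M/(1+M)+O(T^{-1})$.

By Schur's test there are $a\in(0,1/12)$ and $c_0>0$ such that $\D\bar b$ has norm at most $1-c_0$ for each of the norms
\[
\|f\|_{(x)}=\|e^{-a|\cdot-x|}f\|_{L^2}.
\]

For a union $D$ of unit squares, let $\PP_D^\omega$ be the law of $Y$ given $Y=\omega$ outside $D$. We write $\E_D$ for the corresponding conditional expectation. By \eqref{eq:GD}, both $\PP$ and every $\PP_D^0$ satisfy
\begin{equation}\label{eq:GDY}
\E e^{Y(f)}\le e^{C\|f\|^2_{L^2}}.
\end{equation}

Fix a centre $x_0\in\mathbb Z^2$, and put $Q_R=x_0+[-R,R]^2$ for integer $R$. Let $d$ be the $\ell^\infty$ distance, rounded down to an integer. We measure the size of a boundary condition by
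\[
\mathsf n_x(\omega)=\sup_Y|b(Y+\omega)(x)-b(Y)(x)|,\qquad\mathsf N_R(\omega)=\sup_{x\in Q_R}e^{2a\,d(x,Q_R^c)}\,\mathsf n_x(1_{Q_R^c}\omega).
\]
Both are even and subadditive. By \eqref{eq:sigma}, $\mathsf N_R(\omega)\lesssim\sup_{x\in Q_R}\|\omega\|_{(x)}$. For $\omega$ supported outside $Q_R$,
\begin{equation}\label{eq:nN}
\|1_{Q_R}\mathsf n_\cdot(\omega)\|_{(x)}\lesssim e^{-a\,d(x,Q_R^c)/2}\,\mathsf N_R(\omega).
\end{equation}

\begin{lemma}\label{lem:cond}
The following hold uniformly in $D$ and in the boundary conditions.
\begin{enumerate}[a)]
\item Let $v$ be smooth with bounded gradient. Let $Y$ have the law $\PP_D^\omega$ tilted by $e^v$, and let $Y'\sim\PP_D^{\omega'}$. They can be coupled so that, almost surely and for all $x$,
\[
\|1_D(Y-Y')\|_{(x)}\lesssim1+\|1_D\mathsf n_\cdot(\omega-\omega')\|_{(x)}+\sup\|\D v\|_{(x)}.
\]
\item If $|\D v|\le k$ with $k$ constant on unit squares, then $\Var^\omega_D(v)^{1/2}\lesssim\int k$. For $y\notin D$,
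\[
|\D\E_Dv(y)|\le k(y)+C\Var_D^\omega(v)^{1/2}e^{-2a\,d(y,D)}.
\]
\item We have $\E\mathsf N_R^2\lesssim R^4$. For $R'\ge2R$, we have $\E_{Q_{R'}}\mathsf N_R\lesssim R^2+e^{-aR'/4}\mathsf N_{R'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Run the Langevin dynamics of the two measures from equilibrium, with the same noise. Let $\psi$ be their difference on $D$. Splitting $b=\bar b+O(1)$ gives
\[
\tfrac d{dt}\|\psi\|_{(x)}\le-c_0\|\psi\|_{(x)}+C+\|1_D\mathsf n_\cdot(\omega-\omega')\|_{(x)}+\sup\|\D v\|_{(x)}.
\]
Take a limit point of the joint law as $t\to\infty$.

b) Suppose that $v$ is smooth and $1$-Lipschitz for some $\|\cdot\|_{(x)}$. By a), tilting by $e^{\tau v}$ with $|\tau|\le1$ moves the mean of $v$ by at most $C$. Integrating in $\tau$ bounds the exponential moments of $v$ around its mean, so $\Var^\omega_D(v)\lesssim1$.

Applied to the integral of $Y$ over a unit square, and combined with \eqref{eq:newman}, this gives the first claim. Applied to $b(Y)(y)$, with \eqref{eq:sigma}, it gives $\Var_D^\omega(b(y))\lesssim e^{-4a\,d(y,D)}$. The second claim now follows from
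\[
\D\E_Dv(y)=\E_D\D v(y)+\Cov_D^\omega(v,b(y)).
\]

c) By \eqref{eq:Uk},
\[
\mathsf n_x(\omega)\lesssim\sup_ye^{-|x-y|}\big(|\Gamma_M\omega|_1+|P\Gamma_M\omega|_1\big)(y)+\mathsf e(x)|\langle\mathsf e,\omega\rangle|.
\]
The map $y\mapsto\Gamma_M(y-\cdot)\in L^2$ is H\"older of every order below $1$. So \eqref{eq:GDY} and Kolmogorov's criterion bound the $L^2(\PP)$ norm of $|\Gamma_M(1_{Q_R^c}Y)|_1(y)$ by $Ce^{-d(y,Q_R^c)}$, and likewise with $P\Gamma_M$. Summing over unit squares gives $\E\mathsf N_R^2\lesssim R^4$. The same argument applies to $\PP^0_{Q_{R'}}$.

For the last claim, couple $Y\sim\PP^\omega_{Q_{R'}}$ with $Y'\sim\PP^0_{Q_{R'}}$ by a), and write
\[
\mathsf N_R(Y)\le\mathsf N_R(Y')+\mathsf N_R\big(1_{Q_{R'}}(Y-Y')\big)+\mathsf N_R(\omega).
\]
The middle term is controlled by \eqref{eq:nN}. The last is at most $e^{-2a(R'-R)}\mathsf N_{R'}(\omega)$.
\end{proof}

\subsection{A finite size estimate}

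Write $Y(Q)=\int_QY$. The next lemma says that boundary conditions move $Y(Q_r)$ by much less than the perimeter of $Q_r$. Its proof uses that the dimension is two.

\begin{lemma}\label{lem:size}
Let $\theta>0$ and let $r$ be large, depending on $\theta$. For each centre $x_0$, sufficiently close to the limit,
\[
|\E_{Q_{8r}}Y(Q_r)|\le\theta r+e^{-ar/4}\mathsf N_{8r}.
\]
\end{lemma}

\begin{proof}
Let $D=Q_{8r}$ and $H=e^{ar/2}$. If $\mathsf N_{8r}(\omega)>H$, compare with $\PP^0_D$ by Lemma~\ref{lem:cond}\,a) and \eqref{eq:nN}. This bounds the left side by $Cr^2\mathsf N_{8r}/H$, which suffices.

Call $\omega$ \emph{good} if $\mathsf N_{8r}(\omega)\le H$. Let $\PP^\pm$ be $\PP_D^0$ tilted by $e^{\pm Y(h)}$, where $h=He^{-2a\,d(\cdot,D^c)}1_D$. For good $\omega$, the density of $\PP^+$ with respect to $\PP_D^\omega$ is increasing, and that of $\PP^-$ is decreasing. Hence $\PP^-\preceq\PP^\omega_D\preceq\PP^+$ on $D$. Put $\mathsf m=\E^+Y\ge0$. It remains to show that $\int_{Q_r}\mathsf m\le\theta r$.

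\emph{Step 1: an entropy bound.} For $1\le j\le7r$ put
\[
k_j=e^{-a\,d(\cdot,Q_j^c)}1_{Q_j},\qquad m_j=\langle k_j,\mathsf m\rangle.
\]
For good $\omega$, let $g$ be the density of the marginal of $\PP^+$ on $Q_j$ with respect to that of $\PP^\omega_D$. For $y\in Q_j$,
\[
\D\log g(y)=h(y)+\E^+[b(y)\mid Y|_{Q_j}]-\E^\omega_D[b(y)\mid Y|_{Q_j}].
\]
Couple the two conditional laws on $D\setminus Q_j$ by Lemma~\ref{lem:cond}\,a). By \eqref{eq:nN} and the choice of $H$, their difference is bounded in $\|\cdot\|_{(y)}$. Moreover $\mathsf n_y(\omega)\le h(y)\le k_j(y)$. With \eqref{eq:sigma} we obtain
\begin{equation}\label{eq:logg}
|\D\log g|\le Ck_j.
\end{equation}
Thus $CY(k_j)-\log g$ is increasing. Since $\E_D^\omega\log g\le0$ and $\E^\omega_DY\ge-\mathsf m$ on $D$,
\begin{equation}\label{eq:ent}
\E^+\log g\le\E^+\log g-\E^\omega_D\log g\le2Cm_j.
\end{equation}

\emph{Step 2: the entropy is bounded.} Take $\omega=0$. The entropy inequality, \eqref{eq:GDY} and \eqref{eq:ent} give
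\[
\Big(\int_{Q_j}\mathsf m\Big)^2\lesssim r^2m_j.
\]
Put $y_j=m_1+\dots+m_j$. Then $y_j\lesssim\int_{Q_j}\mathsf m$, so $y_j^2\lesssim r^2(y_j-y_{j-1})$. Unless $y_{3r}=0$, this means that $1/y_{j-1}-1/y_j\gtrsim r^{-2}$ for $3r<j\le7r$. Summing gives $y_{3r}\lesssim r$.

Hence there is $j\in(2r,3r]$ with $m_j\lesssim1$, and we fix it. A second use of the entropy inequality with \eqref{eq:GDY} gives
\begin{equation}\label{eq:second}
\E^+Y(Q_r)^2\lesssim r^2.
\end{equation}

\emph{Step 3: from $O(r)$ to $o(r)$.} Let $\mathsf v=\Cov_\PP(Y(Q_r),Y(k_j))$. In the limit, uniformly over $j\in(2r,3r]$,
\[
\mathsf v\lesssim r\,\mathsf S(\{|y|\ge r/2\})+r^2e^{-ar/2}=o(r),
\]
because $\mathsf S$ is finite and $\int k_j\lesssim r$. The limit is translation invariant, so this bound does not depend on $x_0$.

By FKG, the conditional covariance $\Cov^\omega_D(Y(Q_r),Y(k_j))$ is non-negative, and its mean is at most $\mathsf v$. By Lemma~\ref{lem:cond}\,c), $\omega$ is good with probability at least $3/4$. So there is a good $\omega$ whose conditional covariance is at most $2\mathsf v$. Replacing $\omega$ by $-\omega$ if necessary, we may assume that $\bar y=\E_D^\omega Y(Q_r)\le0$. By \eqref{eq:second}, $|\bar y|\lesssim r$.

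Let $g$ be the density for this $\omega$. By \eqref{eq:ent}, $\PP^+(g>J)\lesssim1/\log J$ for $J\ge2$. Using \eqref{eq:newman}, \eqref{eq:logg} and \eqref{eq:second},
\begin{align*}
\E^+Y(Q_r)\le\E^\omega_D\big[g\,(Y(Q_r)-\bar y)\big]
&\le\Cov^\omega_D(g\wedge J,Y(Q_r))+\E^+\big[1_{g>J}|Y(Q_r)-\bar y|\big]\\
&\lesssim J\mathsf v+r(\log J)^{-1/2}.
\end{align*}
Choose $J$ large and then $r$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

Let $f$ be the indicator of $[0,1]^2$, and put $\mathsf c(y)=\Cov(Y(y),Y(f))\ge0$. We derive a linear inequality for $\mathsf c$. Large boundary conditions are dealt with by passing to larger boxes.

Put $R_n=8r\cdot4^{n-1}$ and $c_1=a/32$. Define recursively
\[
v_1=\E_{Q_{R_1}}Y(Q_r),\qquad u_n=(-\tau_n)\vee(v_n\wedge\tau_n),\qquad v_{n+1}=\E_{Q_{R_{n+1}}}(v_n-u_n),
\]
where $\tau_1=\theta r$ and $\tau_{n+1}=CR_n^2e^{-c_1R_n}$. We claim that
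\begin{equation}\label{eq:vn}
|v_n-u_n|\le e^{-c_1R_n}\mathsf N_{R_n},\qquad|\D v_n(y)|\le\ell_ne^{-2a\,d(y,Q_{R_n})},\qquad\ell_n\le e^{C\log^2R_n}.
\end{equation}
The first bound is Lemma~\ref{lem:size} for $n=1$, and it propagates by Lemma~\ref{lem:cond}\,c). The second follows from Lemma~\ref{lem:cond}\,b), which gives $\ell_1\lesssim r^2$ and $\ell_{n+1}\lesssim R_n^2\ell_n$. Here we use that truncation does not increase gradients.

Let $n_1$ be the largest $n$ such that $Q_{2R_n}$ does not meet $[0,1]^2$, and suppose that it exists. Conditional expectations inside that box preserve covariances with $Y(f)$. Therefore
\[
\int_{Q_r}\mathsf c=\sum_{n\le n_1}\Cov(u_n,Y(f))+\Cov(v_{n_1}-u_{n_1},Y(f)).
\]
By \eqref{eq:vn} and Lemma~\ref{lem:cond}\,c), the last term is $O(e^{-c|x_0|})$, with $c>0$ independent of $r$.

In the $n$-th term, replace $u_n$ by $\E_{Q_j}u_n$ for an integer $j\in[3R_n/2,2R_n]$. Since $|u_n|\le\tau_n$, Lemma~\ref{lem:cond}\,b) bounds the gradient of this function by
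\[
C(\tau_n+\ell_ne^{-aR_n})\,e^{-2a\,d(y,Q_j)}1_{y\notin Q_j}.
\]
Apply \eqref{eq:newman} and average over $j$, which gains a factor $R_n^{-1}$. We obtain
\begin{equation}\label{eq:lin}
\int_{x_0+[-r,r]^2}\mathsf c\le\int w(y-x_0)\,\mathsf c(y)\,dy+C_re^{-c|x_0|},
\end{equation}
where
\[
w(y)=C\sum_{n\ge1}\frac{\tau_n+\ell_ne^{-aR_n}}{R_n}\,e^{-2a\,d(y,[-2R_n,2R_n]^2)}.
\]
If $n_1$ does not exist, then $|x_0|\lesssim r$, and \eqref{eq:lin} holds by the choice of $C_r$. As $r\to\infty$, uniformly in $y$,
\[
\sum_{x_0\in\mathbb Z^2}e^{|y-x_0|/r}w(y-x_0)\le C\theta r^2+o(1),
\]
where $C$ does not depend on $\theta$ or $r$.

Pass to the limit in \eqref{eq:lin} for each fixed $x_0$. It then holds for all $x_0$ with $\mathsf c=f+M\,\mathsf S*f\in L^1$. Multiply it by $e_J(x_0)=\min(e^{|x_0|/r},J)$ and sum over $x_0$. This gives
\[
c'r^2\int e_J\mathsf c\le\big(C\theta r^2+o(1)\big)\int e_J\mathsf c+C_r,
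\]
with an absolute constant $c'>0$. Choose $\theta$ small and then $r$ large, absorb the first term on the right, and let $J\to\infty$. This proves \eqref{eq:goal} with $m_*=1/r$. \qed

\section{Osterwalder--Schrader axioms}

We prove Theorem~\ref{thm:OS}. Theorem~\ref{thm:main}\,b) and Fernique's theorem give
\[
\int\exp\big(c\|\varphi\|^2_{H^{-\varepsilon,-n}}\big)\,d\nu<\infty
\]
for every accumulation point $\nu$. This is the regularity axiom. Euclidean invariance of $\SG$ was shown in Section~\ref{sec:unique}.

\subsection{Reflection positivity}

Let $\rho$ be symmetric under $x_1\mapsto-x_1$. Put $w=T^{-1/4}$ and $\rho_T=\rho1_{|x_1|>w}$. Let $\tilde P$ be obtained by multiplying the kernel of $P$ by a smooth radial cut-off, equal to $1$ on $B(0,w/2)$ and supported in $B(0,w)$.

The potential $\lambda_T\int\rho_T\cos(\beta\tilde P\phi)$ is the sum of a function of $\phi$ in the half-plane $\{x_1>0\}$ and of its reflection. Tilting the reflection positive measure $\mu$ by it therefore gives a reflection positive measure \cite[Chapter 6]{GJ}. Under this measure, $\tilde P\phi$ is reflection positive on test functions supported in $\{x_1>w\}$.

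On any fixed ball, the Gaussian field $(P-\tilde P)\phi$ has size $O(e^{-c\sqrt T})$. So its supremum exceeds $T^{-2}$ with $\mu$-probability at most $e^{-T^2}$. The potentials built from $P$ and from $\tilde P$ are both bounded by $C_\rho T$, and outside that event they differ by $O(T^{-1})$. The two tilted measures are therefore asymptotically equal in total variation.

Hence $\tilde P\phi$ has the same limit as $\nu^{\rho_T,T}$. By \eqref{eq:finvol} this limit is $\nu^\rho$. So $\nu^\rho$ is reflection positive, and so are weak limits of such measures.

For $\lambda\le\lambda_0$, the vectors $e^{i\varphi(f)}$, with $f\in C^\infty_c$ supported in the open half-plane, are total in the reconstructed Hilbert space. By Theorem~\ref{thm:gap}, the spectral measure of each such vector, after projecting out the vacuum, has Laplace transform $O(e^{-m_*t})$. It is therefore supported in $[m_*,\infty)$. This gives clustering, uniqueness of the vacuum and the gap.

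\subsection{Non-Gaussianity}

Suppose that $X_\infty=W_\infty+Z_\infty$ is Gaussian. By \eqref{eq:bridge}, the whole process $X$ is then Gaussian. For $t\ge t_*$,
\[
\E[X_{2t}-X_t\mid X_t]=-(G_{2t}-G_t)F_t(X_t).
\]
So $F_t(h;X_t)$ is a Gaussian variable, where $h$ is the kernel $G_{2t}-G_t$ normalised to have integral $1$. By \eqref{eq:first} and Lemma~\ref{lem:apriori}, as $t\to\infty$,
\[
-\frac{F_t(h;X_t)}{\beta\lambda_t}=\Xi_t+o(1)\ \text{ in }L^2,\qquad\Xi_t=\int h\sin(\beta X_t)\in[-1,1].
\]
A Gaussian variable can be this close to a bounded one only if its variance tends to zero. Hence $\Var\Xi_t\to0$.

On the other hand, $\E\Xi_t=0$ by symmetry, and
\[
2\E\Xi_t^2=\iint h(x)h(y)\,\E\big[\cos\beta(X_t(x)-X_t(y))-\cos\beta(X_t(x)+X_t(y))\big]\,dx\,dy.
\]
In the second cosine we may replace $Z_t$ by $Z_{\sqrt t}$, by Lemma~\ref{lem:apriori}. The independent increment $W_{\sqrt t,t}(x)+W_{\sqrt t,t}(y)$ has diverging variance, so this term tends to zero. In the first cosine we may drop $Z_t$, which is uniformly H\"older continuous. What remains is
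\[
\iint h(x)h(y)\,e^{-\beta^2(G_t(0)-G_t(x-y))}\,dx\,dy\ge c>0.
\]
This contradiction completes the proof. \qed

\end{document}
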